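\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tr}{\operatorname{tr}}

\title{Embedding nested cycles in sparse graphs with roll-back}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We adapt the colorful roll-back method of Lund and Xu to graphs that expand strongly only on very small sets.
We use it to prove that, for an absolute constant $K$, every graph of average degree at least $K^k$ contains $k$ edge-disjoint cycles whose vertex sets are nested and whose cyclic orders agree.
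This confirms a conjecture of Thomassen from 1989, which extends a question of Erd\H{o}s.
The conjecture was known for $k=2$.
For larger $k$, the best previous result, due to Dragani\'c, required average degree $2^{O_k(\log^* n)}$ in an $n$-vertex graph.
The exponential dependence on $k$ is best possible.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Which configurations must appear in a graph of large average degree, however many vertices it has?
Subdivisions of a fixed graph are the classical example.
This paper concerns $k$ cycles drawn one inside another.
They differ from a fixed subdivision in that the innermost cycle may have to be long, and all vertices of each cycle have to serve as branch vertices for the next.

Our approach descends from the tree-embedding argument of Friedman and Pippenger \cite{FP} and its refinement by Haxell \cite{Haxell}.
That argument adds one leaf at a time while preserving a Hall-type condition.
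The condition can be chosen so that it also survives the deletion of leaves \cite{DKN,Glebov}, and this is known as {\em roll-back}.
Building on work of Chakraborti and Lund \cite{CL}, Lund and Xu \cite{LX} developed a colorful version, in which the condition is imposed on pairs of a vertex and a color.
They apply it in two stages.
They first reserve a set $W$ such that every graph embedded in $W$, by whatever means, is a valid system of roots.
They then join the roots by growing trees from them and rolling back the parts that are not used.

We show that this two-stage scheme can be carried out in an arbitrary graph of large average degree, with a reserved set $W$ that again induces a graph of large average degree (Theorem \ref{th:linked}).
The scheme can therefore be repeated inside $W$, and each repetition supplies one more cycle.

\subsection{Notation and definitions}

Graphs are finite and simple, and logarithms are natural unless a base is shown.
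We write $|G|$ for the number of vertices of $G$ and $e(U)$ for the number of edges spanned by a vertex set $U$.
The set of vertices outside $U$ with a neighbor in $U$ is $N(U)$.
For a real function $f$ on the vertices, $\|f\|$ is its Euclidean norm.

Cycles $C_1,\ldots,C_k$ are {\em nested without crossings} if they are pairwise edge-disjoint, $V(C_1)\subseteq\cdots\subseteq V(C_k)$, and, for each $i<k$, the vertices of $C_i$ appear on $C_{i+1}$ in the same cyclic order as on $C_i$.

Let $J$ be a graph with $V(J)\subseteq V(G)$, whose edges need not be edges of $G$.
A {\em realization} of $J$ in $G$ is a family of paths $P_e\subseteq G$, one for each $e\in E(J)$, such that $P_e$ joins the ends of $e$ and has length at least $2$, and the interiors of the paths are disjoint from each other and from $V(J)$.

We call $H$ a {\em sublinear expander} if
\begin{equation}\label{eq:expander}
|N(U)|\geq \frac{|U|}{32\log^2|U|}\qquad\text{whenever } 6\leq |U|\leq |H|/2.
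\end{equation}
The next statement is a form of the theorem of Koml\'os and Szemer\'edi \cite{KS}, and we include its short proof.

\begin{proposition}\label{prop:expander}
Every graph of average degree $d>0$ contains a sublinear expander of minimum degree at least $d/4$.
\end{proposition}

\begin{proof}
The function $\psi(x)=1+1/(1+\log x)$ is decreasing on $[1,\infty)$, with values in $(1,2]$.
Choose a nonempty subgraph $H$ that maximizes $\rho\,\psi(|H|)$, where $\rho=|E(H)|/|H|$.
Then $\rho\geq d/4$, and every nonempty $Y\subseteq V(H)$ satisfies
\[
e(Y)\leq \rho|Y|\,\psi(|H|)/\psi(|Y|)\leq\rho|Y|.
\]
Taking complements, every set $U$ meets at least $\rho|U|$ edges.
In particular, the minimum degree is at least $\rho$.

Let $6\leq|U|\leq|H|/2$, and put $y=|U\cup N(U)|$.
We may assume that $y\leq 3|U|/2$, so that $|H|\geq 4y/3$.
All edges meeting $U$ lie in $U\cup N(U)$, and hence
\[
\frac{y}{|U|}\geq\frac{\psi(y)}{\psi(4y/3)}\geq 1+\frac{\log(4/3)}{2(1+\log(2|U|))^2}\geq 1+\frac{1}{32\log^2|U|}.\qedhere
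\]
\end{proof}

\subsection{Embedding nested cycles}

In 1975, Erd\H{o}s \cite{Erdos} asked how many edges force two edge-disjoint cycles with nested vertex sets, with or without a condition on the cyclic orders.
Without that condition, a linear number of edges is enough.
This was shown by Bollob\'as \cite{Bollobas} for two cycles, and by Chen, Erd\H{o}s, and Staton \cite{CES} for any fixed number.
Thomassen \cite{Thomassen89} conjectured that, for every $k$, a sufficiently large constant average degree forces $k$ cycles that are nested without crossings.
Gil Fern\'andez, Kim, Kim, and Liu \cite{GKKL} proved the case $k=2$, and Montgomery raised the general question again in his survey \cite{Montgomery}.

For $k\geq3$, the known bounds depend on the number $n$ of vertices.
Xu, Zeng, and Zhang showed that a polylogarithmic average degree suffices, and Ai, Gutin, and Hao reduced this to $O_k((\log\log n)^2/\log\log\log n)$; see \cite{Draganic} for both results.
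The strongest earlier bound was also obtained by roll-back.

\begin{theorem}[Dragani\'c \cite{Draganic}]\label{th:draganic}
For every $k$ there is a constant $K_k$ such that every $n$-vertex graph of average degree at least $2^{K_k\log^*n}$ contains $k$ cycles that are nested without crossings.
\end{theorem}

Our main result proves Thomassen's conjecture.

\begin{theorem}\label{th:nested}
There is an absolute constant $K$ such that, for every $k\geq1$, every $n$-vertex graph of average degree at least $K^k$ contains cycles $C_1,\ldots,C_k$ that are nested without crossings.
Moreover, they can be chosen with $|C_i|\leq (K\log n)^{3i}$ for each $i$.
\end{theorem}

Theorem \ref{th:nested} is tight up to the value of $K$.
In a bipartite graph, the arc of $C_{i+1}$ between two consecutive vertices of $C_i$ has odd length and is not a single edge.
Hence $|C_{i+1}|\geq3|C_i|$, and $|C_k|\geq4\cdot3^{k-1}$.
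So a complete bipartite graph with $2\cdot3^{k-1}-1$ vertices in one class has no such cycles, and its average degree tends to $4\cdot3^{k-1}-2$ as the other class grows.
The average degree needed to force $k$ cycles nested without crossings is therefore $2^{\Theta(k)}$.
We make no attempt to optimize the base.

\subsection{Linking prescribed vertices}

The cycles are produced by the following theorem, which is not specific to cycles.

\begin{theorem}\label{th:linked}
There is an absolute constant $K_0$ with the following property.
Let $t\geq2$ be an integer, and let $G$ be an $n$-vertex graph of average degree $d\geq K_0t^3$.
Then there is a set $W\subseteq V(G)$ such that
\begin{enumerate}
\item $G[W]$ has average degree at least $d/(K_0t)$, and
\item every graph $J$ with $V(J)\subseteq W$, maximum degree at most $t$, and $|V(J)|,|E(J)|\leq|W|^{1/24}$ has a realization in $G$ by paths of length at most $K_0\log^3n$.
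\end{enumerate}
\end{theorem}

If $G[W]$ contains $k-1$ short cycles that are nested without crossings, then a realization of the outermost one is a $k$th cycle.
This alone proves the conjecture, with average degree $k^{O(k)}$.
To reach $K^k$, we treat graphs with at most $k^{100k}$ vertices by a separate argument.

It is useful to compare this with the proof of Theorem \ref{th:draganic}.
That proof builds all the cycles in a single {\em hybrid expander}: a subgraph $H$ with sublinear expansion, in which sets of size polylogarithmic in $|H|$ expand by a large constant factor.
Dragani\'c also shows that constant average degree does not guarantee such a subgraph.
We avoid this obstruction by asking for strong expansion only up to roughly the order of the smallest dense subgraph of $H$.
That order is the {\em crux} of \cite{HHKLLW,LM}, and it may be far smaller than $\log|H|$.
We place $W$ inside this smallest dense subgraph, so that the inner cycles are small enough to benefit from the expansion.
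The price is that the connecting paths may be much longer than any tree we are able to grow, and we need a new way to keep them disjoint.

Section \ref{sec:roll-back} develops roll-back in this setting.
Section \ref{sec:roots} constructs the set $W$ and proves Theorem \ref{th:linked}, and Section \ref{sec:nested} proves Theorem \ref{th:nested}.

\section{Roll-back in sublinear expanders}\label{sec:roll-back}

Throughout this section, $H$ is a graph, $W$ and $Z$ are disjoint subsets of $V(H)$, and $s\geq1$ and $t\geq2$ are integers.
A {\em request} is a pair $(v,i)\in(W\cup Z)\times[t]$, and we call $i$ its color.
For a set $X$ of requests, let $\Gamma(X)$ be the set of vertices of $Z$ that are adjacent to $v$ for some $(v,i)\in X$.
The pair $(W,Z)$ is {\em $(s,t)$-expanding} if $|\Gamma(X)|\geq2|X|$ for every set $X$ of at most $2s$ requests.

By a {\em forest} we mean a rooted forest $F\subseteq H$ whose set of roots is $W$ and whose other vertices lie in $Z$.
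Its edges are colored by $[t]$ so that each vertex has at most one child of each color.
A request $(v,i)$ is {\em open} unless $v$ is a vertex of $F$ with a child of color $i$.

\begin{definition}
For a forest $F$ and a set $X$ of requests, let
\[
R(X,F)=|\Gamma(X)\setminus V(F)|-\#\{\text{open requests in }X\}.
\]
The forest $F$ is {\em good} if $R(X,F)\geq0$ whenever $|X|\leq2s$.
\end{definition}

If $(W,Z)$ is $(s,t)$-expanding, then the edgeless forest on $W$ is good.
If $F'$ is obtained from $F$ by giving $v$ a new child $a$ of color $i$, then
\begin{equation}\label{eq:change}
R(X,F')-R(X,F)=\mathbf 1[(v,i)\in X]-\mathbf 1[a\in\Gamma(X)].
\end{equation}
The next two lemmas are the versions that we need of the corresponding lemmas of Lund and Xu \cite{LX}.
Their proofs follow \cite{LX}, and the argument goes back to \cite{FFP,FP}.

\begin{lemma}[Removal Lemma]\label{lem:removal}
Deleting a non-root leaf from a good forest leaves a good forest.
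\end{lemma}

\begin{proof}
If $(v,i)\in X$, then $a\in\Gamma(X)$.
So the right side of \eqref{eq:change} is never positive.
\end{proof}

\begin{lemma}[Vertex Extension Lemma]\label{lem:extension}
Suppose that $(W,Z)$ is $(s,t)$-expanding, and let $F$ be a good forest with at most $s$ edges.
If $v\in V(F)$ and $(v,i)$ is open, then $v$ can be given a new child of color $i$ so that the forest remains good.
\end{lemma}

\begin{proof}
Call $X$ {\em tight} if $|X|\leq2s$ and $R(X,F)=0$.
At most $s$ vertices of $F$ lie in $Z$, so a tight set satisfies $2|X|\leq|\Gamma(X)|\leq|X|+s$, and hence $|X|\leq s$.
The function $R(\cdot,F)$ is submodular.
Thus, for tight sets $X$ and $Y$,
\[
R(X\cup Y,F)+R(X\cap Y,F)\leq0.
\]
Both terms are nonnegative because $F$ is good, so $X\cup Y$ is tight.

It follows that the union $X^*$ of all tight sets that do not contain $(v,i)$ is tight.
Since $R(X^*\cup\{(v,i)\},F)\geq0$ and $(v,i)$ is open, $v$ has a neighbor $a\in Z\setminus(V(F)\cup\Gamma(X^*))$.
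Make $a$ the new child.
By \eqref{eq:change}, $R(X,\cdot)$ decreases only if $(v,i)\notin X$ and $a\in\Gamma(X)$, and then it decreases by one.
Such a set $X$ is not tight, so the new forest is good.
\end{proof}

In \cite{LX}, two trees are joined by a single edge, because the host has an edge between any two large sets.
In a sublinear expander we have to join them by a path, as in \cite{Draganic}.
Here one such path may have more than $s$ vertices, and it could block every route out of a root that is still waiting to be connected.
For this reason we do not choose the paths one after another.
Instead, we find for each edge of $J$ a random path that is so well spread that independent choices are unlikely to meet.
This is a finite analogue of the way in which isoperimetric inequalities produce flows of finite energy \cite{Thomassen92}.
It rests on the following lemma.

\begin{lemma}\label{lem:light}
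Let $M$ be sufficiently large, and let $H$ be a sublinear expander on $n$ vertices.
Let $A,Q\subseteq V(H)$ be disjoint, with $|A|\geq M$ and $|Q|\leq M^{4/5}$.
Let $w:V(H)\to[0,\infty)$ satisfy $\|w\|\leq1$.
Then more than $n/2$ vertices can be reached from $A$ by a path in $H-Q$ of length at most $100\log^3n$ whose vertices, apart from the first, have total weight at most $M^{-1/3}$.
\end{lemma}

\begin{proof}
Put $A_0=A$.
As long as $x_i=|A_i|$ is at most $n/2$, let
\[
A_{i+1}=A_i\cup\{v\in N(A_i)\setminus Q: w(v)\leq x_i^{-2/5}\}.
\]
At most $x_i^{4/5}$ vertices have weight above $x_i^{-2/5}$.
Since $x_i\geq M$ is large, \eqref{eq:expander} gives
\[
x_{i+1}-x_i\geq\frac{x_i}{32\log^2x_i}-2x_i^{4/5}\geq\frac{x_i}{64\log^2x_i}.
\]
Hence, for each $y\geq M$, there are at most $65\log^2(2y)$ steps with $y\leq x_i<2y$.
Summing over the values $y=2^jM\leq n/2$, the process stops after at most $65\log^2n\cdot\log_2n\leq100\log^3n$ steps, with a set of more than $n/2$ vertices.

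Each vertex of this set is reached from $A$ by a path in $H-Q$ that uses at most one vertex from each set $A_{i+1}\setminus A_i$.
Apart from its first vertex, the path has weight at most
\[
\sum_{j\geq0}65\log^2(2^{j+1}M)\,(2^jM)^{-2/5}=O(M^{-2/5}\log^2M),
\]
which is at most $M^{-1/3}$ for large $M$.
\end{proof}

In the next lemma, the threshold $s_0$ does not depend on the order of $H$.

\begin{lemma}[Path Connection Lemma]\label{lem:connection}
There is an absolute constant $s_0$ such that the following holds for $s\geq s_0$.
Let $H$ be a sublinear expander on $n$ vertices, and let $(W,Z)$ be $(s,t)$-expanding.
Let $J$ be a graph with $V(J)\subseteq W$, maximum degree at most $t$, and $|V(J)|,|E(J)|\leq s^{1/12}$.
Then $J$ has a realization in $H$ by paths of length at most $210\log^3n$.
\end{lemma}

\begin{proof}
Let $h=\lfloor\frac14\log_2s\rfloor$ and $q=2^h$.
Then $q$ is large, $q^4\leq s$, and $s^{1/12}\leq2q^{1/3}$.

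For each edge $e$ of $J$ and each end $u$ of $e$, give $u$ a child, and make this child the top of a complete binary tree $T_{e,u}$ with $q$ leaves.
We use different colors for the different edges of $J$ at $u$, and colors $1$ and $2$ inside the binary trees.
This takes at most $8q^{4/3}\leq s$ edges, so Lemma \ref{lem:extension} provides a good forest $F$ of this shape.
Let $Q$ be the union of $V(J)$ and all the sets $V(T_{e,u})$.
Then $|Q|\leq10q^{4/3}\leq q^{8/5}$.

For $e=uv\in E(J)$, let $\mathcal P_e$ be the set of all $u,v$-paths in $H$ that have length between $2$ and $210\log^3n$ and whose interiors meet $Q$ only in $T_{e,u}\cup T_{e,v}$.
We claim that, for every $e\in E(J)$ and every $w:V(H)\to[0,\infty)$ with $\|w\|\leq1$,
\begin{equation}\label{eq:cheap}
\text{some }P\in\mathcal P_e\text{ satisfies}\sum_{z\in V(P)\setminus Q}w(z)\leq q^{-2/5}.
\end{equation}

To prove this, extend $F$ temporarily.
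Give each leaf of $T_{e,u}$ and $T_{e,v}$ a child, and make it the top of a complete binary tree of height $2h$.
This adds at most $4q^3$ edges, so the total stays below $s$ and Lemma \ref{lem:extension} applies.
The temporary trees are disjoint from each other and from $Q$, and each has at least $q^2$ vertices.
Among the $q$ of them attached to $T_{e,u}$, there is one on which the sum of $w^2$ is at most $1/q$.
Let $A$ be its vertex set, so that every vertex of $A$ has weight at most $q^{-1/2}$.
Choose $A'$ in the same way for $T_{e,v}$.

Apply Lemma \ref{lem:light} to $A$ and to $A'$, with $M=q^2$.
Some vertex is reached from both.
Together with the tree paths from $u$ into $A$ and from $v$ into $A'$, this gives a $u,v$-walk of length at most $2(3h+2)+200\log^3n\leq210\log^3n$.
The interior of the walk meets $Q$ only in $T_{e,u}\cup T_{e,v}$, and its vertices outside $Q$ have total weight at most
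\[
2(2h+1)q^{-1/2}+2q^{-2/3}\leq q^{-2/5}.
\]
The walk does not use an edge joining $u$ and $v$, so a $u,v$-path formed from its edges satisfies \eqref{eq:cheap}.
Now roll back the temporary trees.
By Lemma \ref{lem:removal} we return to the good forest $F$, and the same space is available for the next edge of $J$.
This proves the claim.

For $P\in\mathcal P_e$, let $\chi_P$ be the indicator function of $V(P)\setminus Q$.
Let $f_e$ be the point of least norm in the convex hull of these functions.
Then $\langle f_e,\chi_P-f_e\rangle\geq0$ for all $P\in\mathcal P_e$.
If $f_e\neq0$, then \eqref{eq:cheap} with $w=f_e/\|f_e\|$ gives a path $P$ with
\[
\|f_e\|^2\leq\langle f_e,\chi_P\rangle\leq q^{-2/5}\|f_e\|.
\]
So $\|f_e\|\leq q^{-2/5}$ in all cases.

Independently for each $e$, choose a random path $P_e\in\mathcal P_e$ with $\mathbb E\chi_{P_e}=f_e$.
For $e\neq e'$, the probability that $P_e$ and $P_{e'}$ share a vertex outside $Q$ is at most $\langle f_e,f_{e'}\rangle\leq q^{-4/5}$.
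There are at most $2q^{2/3}$ pairs of edges, so with positive probability no two paths share a vertex outside $Q$.
Inside $Q$, their interiors lie in different trees and avoid $V(J)$.
The paths therefore form a realization of $J$.
\end{proof}

\section{Reserving a dense set of roots}\label{sec:roots}

To apply the Path Connection Lemma we need an expanding pair $(W,Z)$.
Lund and Xu obtain their reserved set from the assumption that any two large sets are joined by an edge.
We have only a minimum degree condition, and we take $W$ inside a smallest dense subgraph.
This choice makes $W$ dense, and it also keeps $|W|$ polynomial in the range $s$ of the expansion.

\begin{lemma}\label{lem:roots}
Let $t\geq2$, and let $H$ have minimum degree at least $\delta\geq10^7t^3$.
Put $\beta=\delta/(10^5t)$.
Then there are an integer $s\geq\sqrt\beta$ and an $(s,t)$-expanding pair $(W,Z)$ such that $|W|\leq s^2$ and $H[W]$ has average degree at least $\beta/200$.
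\end{lemma}

\begin{proof}
Let $U_0$ be a smallest nonempty vertex set with $e(U_0)\geq\beta|U_0|$, and put $c=|U_0|$.
Such a set exists because $V(H)$ is one, and $c>2\beta\geq200t^2$.
We first note that
\begin{equation}\label{eq:sparse}
e(U)\leq4\beta|U|\qquad\text{whenever }|U|\leq2c.
\end{equation}
Indeed, split $U$ into five parts that are as equal as possible.
The union of any two parts has fewer than $c$ vertices, and so spans at most $\beta$ edges per vertex.
Summing over the ten pairs of parts gives \eqref{eq:sparse}.

Form $W_1$ by taking each vertex of $U_0$ independently with probability $1/10$.
Let $W_0$ be the set of $v\in W_1$ with at most $\deg_H(v)/2$ neighbors in $W_1$.
Consider an edge $uv$ inside $U_0$, and condition on $u,v\in W_1$.
The expected number of other neighbors of $v$ in $W_1$ is at most $\deg_H(v)/10$.
If $v\notin W_0$, then their number exceeds $\deg_H(v)/2-1\geq2\deg_H(v)/5$, which has probability at most $1/4$.
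The same holds for $u$.
So the edge lies in $W_0$ with probability at least $1/200$, and we may fix an outcome with $e(W_0)\geq\beta c/200$.

Start with $B=\emptyset$.
As long as some vertex outside $W_0\cup B$ has fewer than $\delta/4$ neighbors outside $W_0\cup B$, add it to $B$.
Each addition increases $e(W_0\cup B)$ by more than $3\delta/4$.
While $|B|\leq c$, \eqref{eq:sparse} gives $3\delta|B|/4\leq8\beta c$, and so
\begin{equation}\label{eq:B}
|B|\leq11\beta c/\delta<c.
\end{equation}
Hence $|B|$ never reaches $c$, and \eqref{eq:B} holds at the end of the process.
Let $Z=V(H)\setminus(W_0\cup B)$.
Let $W$ be the set of vertices of $W_0$ with at least $\delta/4$ neighbors in $Z$, and put $W'=W_0\setminus W$.
Every vertex of $W\cup Z$ has at least $\delta/4$ neighbors in $Z$.

We show that deleting $W'$ costs few edges.
A vertex $v\in W'$ has at least $\deg_H(v)/2$ neighbors outside $W_0$, and hence at least $\deg_H(v)/4$ neighbors in $B$.
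By \eqref{eq:sparse},
\[
\frac{\delta|W'|}{4}\leq\frac14\sum_{v\in W'}\deg_H(v)\leq e(W'\cup B)\leq4\beta(|W'|+|B|).
\]
As $\delta\geq32\beta$, this implies $|W'|\leq|B|$.
The number of edges inside $W_0$ that meet $W'$ is then at most
\[
\frac12\sum_{v\in W'}\deg_H(v)\leq16\beta|B|\leq\frac{176\beta^2c}{\delta}\leq\frac{\beta c}{400}.
\]
Thus $e(W)\geq\beta c/400$.
Since $|W|\leq c$, the average degree of $H[W]$ is at least $\beta/200$.

Finally, let $s=\lfloor c/(4t)\rfloor$.
Since $c>200t^2$, we have $s\geq\sqrt c$, and so $s\geq\sqrt\beta$ and $|W|\leq s^2$.
Suppose that a set $X$ of at most $2s$ requests has $|\Gamma(X)|<2|X|$.
Let $S$ be the set of vertices that appear in $X$, and put $Y=S\cup\Gamma(X)$.
Then $|X|\leq t|S|$ and $|S|\leq2s$, so $|Y|\leq3t|S|\leq2c$.
Each vertex of $S$ has at least $\delta/4$ neighbors in $\Gamma(X)$.
By \eqref{eq:sparse},
\[
\delta|S|/8\leq e(Y)\leq12\beta t|S|,
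\]
which contradicts the choice of $\beta$.
So $(W,Z)$ is $(s,t)$-expanding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:linked}]
By Proposition \ref{prop:expander}, $G$ contains a sublinear expander $H$ of minimum degree at least $\delta=d/4$.
If $K_0$ is large enough, then Lemma \ref{lem:roots} applies to $H$ and gives an $(s,t)$-expanding pair $(W,Z)$ with $s\geq s_0$.
The average degree of $G[W]$ is at least $d/(8\cdot10^7t)$.
Since $|W|^{1/24}\leq s^{1/12}$, the second assertion follows from Lemma \ref{lem:connection}.
\end{proof}

\section{Embedding nested cycles}\label{sec:nested}

Each application of Theorem \ref{th:linked} multiplies the length of the outer cycle by up to $K_0\log^3n$.
Over $k$ rounds we can afford this provided that the graphs involved have more than $k^{100k}$ vertices.
The following proposition covers smaller graphs.
It is needed only to obtain the correct dependence on $k$.

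\begin{proposition}\label{prop:small}
Let $k$ be sufficiently large.
Every graph with at most $k^{100k}$ vertices and average degree at least $e^{80k}$ contains cycles $C_1,\ldots,C_k$ that are nested without crossings, with $|C_i|\leq k^i$ for each $i$.
\end{proposition}

We prove it by gluing together random short cycles, and this requires three lemmas.
In what follows, $\mathbf A$ is the adjacency matrix of $H$.
The first lemma is a standard regularization, in the spirit of \cite{PRS}.

\begin{lemma}\label{lem:regular}
Let $\rho\geq1$, and let $G$ have $n$ vertices and $\rho n$ edges, with $e(U)\leq\rho|U|$ for every $U\subseteq V(G)$.
Then $G$ has a subgraph with maximum degree at most $7\rho$ and average degree at least $\rho/(4\log_2n)$.
\end{lemma}

\begin{proof}
Every subgraph has a vertex of degree at most $2\rho$, so $G$ has an orientation with all out-degrees at most $2\rho$.
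For some $y\geq1$, the set $Y$ of vertices with in-degree in $[y,2y)$ receives at least $\rho n/(2\log_2n)$ edges.
Put $p=\min\{1,\rho/y\}$, so that $|Y|\leq pn$.
Let $S$ contain each vertex independently with probability $p$.
Define $H$ on $S\cup Y$ by keeping each edge directed from $u\in S$ to $v\in Y$ for which $v$ has at most $5\rho$ in-neighbors in $S$.
Its maximum degree is at most $7\rho$.

Given $u\in S$, the expected number of other in-neighbors of $v$ in $S$ is at most $2\rho$.
By Markov's inequality, each edge directed into $Y$ is kept with probability at least $p/2$.
Hence $\mathbb E|E(H)|\geq p\rho n/(4\log_2n)$, while $\mathbb E|H|\leq2pn$.
Some outcome has the required average degree.
\end{proof}

The second lemma is a balanced supersaturation statement of the kind introduced by Morris and Saxton \cite{MS}.
Its proof uses Janzer's method of counting closed walks \cite{Janzer}.

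\begin{lemma}\label{lem:cycles}
Let $H$ have at most $n$ vertices, maximum degree at most $\Delta$, and average degree at least $\delta>0$.
Let $\ell\geq2$ be an integer, and suppose that $\theta:=256\,\ell^3\Delta n^{1/\ell}\delta^{-2}\leq1$.
Then there is a nonempty family $\mathcal C$ of $2\ell$-cycles in $H$ with the following property.
If $\sigma$ is a path of length between $1$ and $\ell$, and $\sigma'$ extends $\sigma$ by one edge, then at most a $\theta$-fraction of the members of $\mathcal C$ that contain $\sigma$ also contain $\sigma'$.
\end{lemma}

\begin{proof}
Let $T=\tr\mathbf A^{2\ell}$ be the number of closed walks $(v_j)_{j\in\mathbb Z/2\ell\mathbb Z}$.
Since $T\geq\delta^{2\ell}$, H\"older's inequality applied to the eigenvalues gives
\[
\tr\mathbf A^{2\ell-2}\leq n^{1/\ell}T^{1-1/\ell}\leq n^{1/\ell}\delta^{-2}T.
\]
Put $\theta_0=\theta/(16\ell^2)$.
A closed walk has $4\ell$ directed steps $v_j\to v_{j\pm1}$.
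Call such a step {\em light} if
\[
\mathbf A^{\ell-1}(v_{j\pm1},v_{j+\ell})\leq\theta_0\,\mathbf A^{\ell}(v_j,v_{j+\ell}).
\]
The definition gives the following fact.
\begin{itemize}
\item[$(*)$] Fix a vertex $z$ and the values of $v_{j-\ell},\ldots,v_j$.
In at most a $\theta_0$-fraction of the closed walks with these values, $v_{j+1}=z$ and the step $v_j\to v_{j+1}$ is light.
\end{itemize}
For adjacent $b$ and $z$, there are $\mathbf A^{\ell-1}(z,a)\mathbf A^\ell(b,a)$ closed walks with $(v_0,v_1,v_\ell)=(b,z,a)$.
So the number of closed walks in which $v_0\to v_1$ is not light is at most
\[
\frac{\Delta}{\theta_0}\sum_{z,a}\mathbf A^{\ell-1}(z,a)^2=\frac{\Delta}{\theta_0}\tr\mathbf A^{2\ell-2}\leq\frac{T}{16\ell}.
\]
By symmetry, all steps are light in at least $3T/4$ closed walks.
Any two positions are at cyclic distance at most $\ell$, so $(*)$ shows that at most $2\ell^2\theta_0T\leq T/8$ of these walks repeat a vertex.
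This leaves a family of more than $T/2$ labeled cycles with all steps light, and it is invariant under rotation and reflection.

For a walk $\sigma$ of length between $1$ and $\ell$, let $m(\sigma)$ be the number of all closed $2\ell$-walks that begin with $\sigma$.
Whenever the number of members of the current family that begin with such a $\sigma$ is positive but less than $m(\sigma)/(16\ell^2)$, delete these members, together with their rotations and reflections.
Each $\sigma$ is used at most once, and the numbers $m(\sigma)$ sum to $\ell T$.
So we delete at most $4\ell\cdot\ell T/(16\ell^2)=T/4$ members, and a nonempty family remains.
If some remaining member begins with $\sigma$, then at least $m(\sigma)/(16\ell^2)$ do.
By $(*)$, at most $\theta_0m(\sigma)$ of them continue to any given vertex.
Forgetting the labels gives $\mathcal C$.
\end{proof}

The third lemma says that a step in a locally sparse graph spreads out a probability distribution.
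The bound on the spectral radius in its proof is due to Hayes \cite{Hayes}.

\begin{lemma}\label{lem:smooth}
Let $H$ have maximum degree at most $\Delta$, and suppose that $e(U)\leq\beta|U|$ whenever $|U|\leq x$.
Then every probability distribution $f$ on $V(H)$ satisfies
\[
\|\mathbf Af\|\leq\sqrt{8\beta\Delta}\,\|f\|+3\Delta x^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $S=\{v:f(v)>2/x\}$ and $S'=\{v:(\mathbf Af)(v)>2\Delta/x\}$.
The entries of $\mathbf Af$ sum to at most $\Delta$, so both sets have at most $x/2$ elements.
The restriction of $\mathbf Af$ to the complement of $S'$ has norm at most $\Delta\sqrt{2/x}$.
The same bound holds for $\mathbf Ag$, where $g$ is the restriction of $f$ to the complement of $S$.
What remains has norm at most $\|f\|$ times the operator norm of the adjacency matrix of $H[S\cup S']$.
This graph has an orientation with out-degrees at most $2\beta$, so its adjacency matrix is $\mathbf B+\mathbf B^{\mathsf T}$, where $\mathbf B$ has row sums at most $2\beta$ and column sums at most $\Delta$.
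The operator norm of $\mathbf B$ is at most $\sqrt{2\beta\Delta}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Let $G$ be the given graph.
We first pass to a subgraph that is much denser than all of its small subgraphs, and then embed a fixed system of nested cycles into it at random.

\medskip\noindent{\em Choosing the host.}
Let $\rho(x)$ be the maximum of $e(U)/|U|$ over nonempty sets $U\subseteq V(G)$ with $|U|\leq x$.
For integers $m\geq0$, put
\[
x_m=\exp(50k\,2^m),\qquad h_m=4(m+1)^22^m,\qquad \omega_m=x_m^{1/h_m}=\exp\left(\frac{50k}{4(m+1)^2}\right).
\]
We have $\rho(x_0)\leq e^{50k}$ and $\prod_m\omega_m\leq e^{21k}$, while $|E(G)|/|G|>e^{71k}$.
Hence $\rho(x_{m+1})>\omega_m\rho(x_m)$ for some $m$.
Fix such an $m$, and write $x=x_m$, $h=h_m$, $\omega=\omega_m$, $\beta=\rho(x)$, and $\rho=\rho(x^2)$.
Thus $\rho>\omega\beta\geq\omega/2$.
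The strict inequality forces $x<|G|\leq k^{100k}$, and so $2^m\leq2\log k$.
It follows that
\begin{equation}\label{eq:sizes}
h=O(\log^2k),\qquad\log x\leq100k\log k,\qquad\log\omega\geq\sqrt k.
\end{equation}

Apply Lemma \ref{lem:regular} to a subgraph attaining $\rho(x^2)$.
We obtain a graph $H$ with at most $x^2$ vertices, maximum degree at most $\Delta=7\rho\geq\omega$, and average degree at least $\delta=\rho/(8\log_2x)$.
Let $\ell=20h$, and let $\theta$ be as in Lemma \ref{lem:cycles} with $n=x^2$.
Since $x^{2/\ell}=\omega^{1/10}$, \eqref{eq:sizes} gives
\begin{equation}\label{eq:theta}
\theta\Delta=256\,\ell^3(56\log_2x)^2\omega^{1/10}\leq\omega^{1/8},\qquad
\theta\leq\omega^{-7/8},\qquad
\theta\sqrt{8\beta\Delta}\leq\omega^{-1/4}.
\end{equation}
Let $\mathcal C$ be the family given by Lemma \ref{lem:cycles}.

\medskip\noindent{\em The graph to be embedded.}
Let $C_1$ be a $2\ell$-cycle.
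For $i<k$, obtain $C_{i+1}$ by replacing each edge $e$ of $C_i$ with a new path $D_e$ of length $2\ell-1$.
These cycles are nested without crossings, and $|C_i|\leq(2\ell)^i\leq k^i$.
Their union $O$ has at most $(2\ell)^k$ vertices and maximum degree at most $2k$.
It suffices to embed $O$ in $H$.

The {\em faces} of $O$ are $C_1$ and the cycles $D_e+e$.
They form a tree with root $C_1$ and $k$ levels, in which the parent of $D_e+e$ is the face that introduced the edge $e$.
Each vertex is introduced by exactly one face.
If $z$ is an interior vertex of $D_e$, then it is within $\ell-1$ steps of exactly one end of $D_e$ along this path.
The {\em predecessor} of $z$ is its neighbor on $D_e$ in the direction of that end.

Define a random homomorphism $\phi:O\to H$ as follows.
Map $C_1$ onto a fixed member of $\mathcal C$.
Treat the other faces in an order in which parents come first, and map $D_e+e$ onto a uniformly random member of $\mathcal C$ that contains $\phi(e)$.
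We call this the {\em free} process.
Suppose that $z$ is an interior vertex of $D_e$ with predecessor $z^-$.
Apply Lemma \ref{lem:cycles} to the image of the path that starts with $e$ and continues along $D_e$ to $z^-$.
Conditional on the earlier faces and on this image, every $v\in V(H)$ satisfies
\begin{equation}\label{eq:step}
\Pr(\phi(z)=v)\leq\theta\,\mathbf A(\phi(z^-),v).
\end{equation}

Let $r=2h+\ell$.
The {\em guarded} process is the same, except that each face is conditioned on the event that no new vertex $z$ receives the image of an earlier vertex within distance $r$ of $z$ in $O$.
By \eqref{eq:sizes}, \eqref{eq:theta}, and \eqref{eq:step}, this event fails with probability at most $2\ell(2k)^{r+1}\theta\leq1/2$, whatever the history.
So the guarded process is well defined, and it gives different images to any two distinct vertices at distance at most $r$.

\medskip\noindent{\em Distant pairs.}
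Let $z$ and $z'$ be at distance more than $r$ in $O$.
We first bound $\Pr(\phi(z)=\phi(z'))$ in the free process.
Let $L$ be the lowest common ancestor of the faces that introduce $z$ and $z'$.
Any two vertices of $L$ are at distance at most $\ell$, so we may assume that $z$ is at distance more than $h$ from $L$.
Consider the path in the tree of faces from $L$ down to the face that introduces $z$.
Every vertex of a face on this path either lies on $L$ or is introduced by a face on the path strictly below $L$.
Hence we can follow predecessors to obtain $z=z_0,z_1,\ldots,z_h$, all of which are introduced strictly below $L$ on this path.

Condition on the images of the face that introduces $z'$ and of all its ancestors.
This fixes $\phi(z')$, and the faces below $L$ on the path towards $z$ still follow the free process.
Let $f_j$ be the conditional distribution of $\phi(z_j)$.
By \eqref{eq:step}, $f_j\leq\theta\mathbf Af_{j+1}$ pointwise for $j<h$.
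Lemma \ref{lem:smooth} and \eqref{eq:theta} give
\[
\|f_j\|\leq\omega^{-1/4}\|f_{j+1}\|+3\omega^{1/8}x^{-1/2}.
\]
Since $\|f_h\|\leq1$ and $\omega^h=x$, we obtain $\|f_0\|\leq x^{-1/4}+6\omega^{1/8}x^{-1/2}\leq2x^{-1/4}$.
So $\Pr(\phi(z)=\phi(z'))\leq2x^{-1/4}$ in the free process.

This event is determined by the faces that introduce $z$ and $z'$ and their ancestors, which are at most $2k$ faces in all.
Given any history, guarding multiplies the probability of each choice for a face by at most $2$.
So in the guarded process the event has probability at most $4^k\cdot2x^{-1/4}$.
There are at most $(2\ell)^{2k}/2$ pairs $z,z'$, and $4\ell=320(m+1)^22^m\leq\exp(6\cdot2^m)$.
The probability that the guarded process is not injective is therefore at most
\[
(4\ell)^{2k}x^{-1/4}\leq\exp\left(12k\,2^m-12.5k\,2^m\right)<1.
\]
Thus $H$ contains a copy of $O$.
\end{proof}

It remains to combine Proposition \ref{prop:small} with Theorem \ref{th:linked}.

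\begin{proof}[Proof of Theorem \ref{th:nested}]
We may assume that $k$ is at least a large constant $k_0$.
For smaller $k$, we increase $K$, find $k_0$ cycles, and discard the outer ones.
Let $K_0\geq10$ be as in Theorem \ref{th:linked}, and let $G$ have $n$ vertices and average degree at least $(2K_0e^{80})^k$.

Put $G_k=G$.
For $i=k-1,\ldots,1$, apply Theorem \ref{th:linked} to $G_{i+1}$ with $t=2$, and let $G_i$ be the subgraph of $G_{i+1}$ induced by the resulting set $W$.
Each application divides the average degree by at most $2K_0$, so every $G_i$ has average degree at least $e^{80k}$.
Write $n_i=|G_i|$, so that $n_1\leq\cdots\leq n_k=n$.
If $n_1\leq k^{100k}$, then Proposition \ref{prop:small} finds the cycles in $G_1$, and the length bounds hold because $k\leq\log n$.

Suppose that $n_1>k^{100k}$.
The ratio $y^{1/24}/(\log y)^{3k}$ is increasing for $\log y\geq72k$, and at $y=k^{100k}$ its logarithm is $(100/24-3-o(1))k\log k$.
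Hence
\begin{equation}\label{eq:room}
(K_0\log^3n_i)^k\leq n_i^{1/24}\qquad\text{for every }i.
\end{equation}
We construct cycles $C_i\subseteq G_i$ with $|C_i|\leq(K_0\log^3n_i)^i$.
The graph $G_1$ has a subgraph of minimum degree at least $3$, and so it has a cycle $C_1$ of length at most $2\log_2n_1+2\leq K_0\log^3n_1$.

Suppose that $C_1,\ldots,C_i$ have been constructed and are nested without crossings, where $i<k$.
By \eqref{eq:room} and the choice of $G_i$, the graph $J=C_i$ has a realization in $G_{i+1}$ by paths of length at most $K_0\log^3n_{i+1}$.
The union of these paths is a cycle $C_{i+1}$ that passes through the vertices of $C_i$ in their cyclic order, and $|C_{i+1}|\leq(K_0\log^3n_{i+1})^{i+1}$.
Every edge of $C_{i+1}$ has an end outside $V(C_i)$, so $C_{i+1}$ shares no edge with $C_1,\ldots,C_i$.
This completes the induction and the proof.
\end{proof}

\end{document}
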